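\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
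\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\de}{\mathrm{d}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\Pl}{\mathsf{Pl}}
\newcommand{\DATA}{\mathsf{DATA}}
\DeclareMathOperator{\tnh}{th}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title{The Krauth--M\'ezard Threshold for the Ising Perceptron at Every Margin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every margin $\kappa\in\R$, the capacity of the Ising perceptron converges in probability to the constant $\alpha_\star(\kappa)$ predicted by Krauth and M\'ezard. At every smaller density, the number of solutions grows at the rate given by the replica-symmetric Gardner formula. The disorder may have any i.i.d.\ law with mean zero and variance one. The capacity was previously known at $\kappa=0$, from work of Ding--Sun and Huang together with Shmalo's computer-assisted verification of their numerical conditions. Our proof assumes no numerical condition and needs no computer assistance.
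\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

The Ising perceptron, which goes back to \cite{Wen62,Cov65}, asks how many random patterns a neuron with binary weights can store. Fix a margin $\kappa\in\R$ and let $\Sigma_N=\{\pm1\}^N$. Let $g^1,g^2,\ldots\in\R^N$ have i.i.d.\ entries, drawn from a fixed law with mean $0$ and variance $1$. The solutions of the first $M$ constraints form the set
\[
 S_N^M=\left\{x\in\Sigma_N:\ \frac{g^a\cdot x}{\sqrt N}\ge\kappa\quad\text{for all }1\le a\le M\right\}.
\]
With $M_N=\sup\{M:S_N^M\ne\emptyset\}$, the \textbf{capacity} is $M_N/N$.

The replica method \cite{GD88,KM89} gives an explicit prediction $\sG_\star(\alpha)$ for $\frac1N\log|S_N^{\lfloor\alpha N\rfloor}|$, called the Gardner formula. Krauth and M\'ezard \cite{KM89} conjectured that this prediction is correct as long as it is positive, and that the capacity is the density $\alpha_\star(\kappa)$ at which it vanishes. Both quantities are defined in \S\ref{subsec:km}.

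At zero margin, the capacity was determined in three steps. Ding and Sun \cite{DS18} proved the lower bound, assuming a numerical condition on a function of one variable. Huang \cite{Hua24} proved the upper bound, assuming a condition on a function of two variables. Shmalo \cite{Shm26} then gave a computer-assisted verification of both conditions.

\begin{thm}[\cite{DS18,Hua24,Shm26}]
For gaussian disorder and $\kappa=0$, $M_N/N\to\alpha_\star(0)\approx0.833$ in probability.
\end{thm}

Huang's upper bound is stated for general $\kappa$, under four numerical conditions that depend on $\kappa$ \cite[Theorem 3.6]{Hua24}. Our main result is the conjecture itself, for all margins and without conditions.

\begin{thm}
\label{thm:intro}
For every $\kappa\in\R$ and every disorder law with mean $0$ and variance $1$, we have $M_N/N\to\alpha_\star(\kappa)$ in probability. Moreover, for every $0<\alpha<\alpha_\star(\kappa)$,
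\[
 \frac1N\log\big|S_N^{\lfloor\alpha N\rfloor}\big|\to\sG_\star(\alpha)>0\qquad\text{in probability}.
\]
\end{thm}

Theorem~\ref{thm:intro} is contained in Theorem~\ref{thm:main}. We do not verify the first and second moment conditions of \cite{DS18,Hua24}. We follow a route on which they do not arise. Their place is taken by two elementary inequalities, one for the inverse Mills ratio and one for the binary entropy (Lemmas~\ref{lem:mills} and \ref{lem:spin}), neither of which involves $\kappa$ or $\alpha$.

\subsection{Related work}

The first rigorous bounds on the capacity are due to \cite{KR98,Tal99}, and the upper bound $0.847$ at $\kappa=0$ is due to \cite{AT24}. The Gardner formula was proved at small density by Talagrand \cite[Chapter 9]{Tal11}, and for more general activations by Bolthausen, Nakajima, Sun and Xu \cite{BNSX22}. A sharp threshold sequence exists by \cite{Xu21,NS23}, and Nakajima and Sun \cite{NS23} showed that it is universal over subgaussian disorder. Nakajima \cite{Nak25} proved analytically that the replica-symmetric equations have at most one solution when $\kappa\ge0$. First-order asymptotics as $\kappa\to+\infty$ appear in \cite{JL26}. To our knowledge, the exact capacity was not known for any $\kappa\neq0$. The capacity is known for the spherical perceptron with $\kappa\ge0$ \cite{ST03}, where the problem is convex, and for the symmetric binary perceptron \cite{APZ19,PX21,ALS21}, where it agrees with the first moment bound.

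Parisi-type formulas for perceptrons at positive temperature have been obtained recently. The preprint \cite{OAI26} expresses the free energy of the Ising perceptron with a bounded potential as an infimum over overlap paths. See \cite{CM26} for a Hamilton--Jacobi treatment and for an account of related formulas of Fu and Sohn. Our upper bound for soft constraints, Proposition~\ref{ppn:upper}, can be deduced from \cite{OAI26} by taking a constant path and using the concavity theorem included there. A closely related replica-symmetric bound is \cite[Proposition 3.5]{CCM26}. We give a short direct proof, which needs neither ultrametricity nor cascades. The main contribution of this paper is the matching lower bound, which says that replica symmetry persists until the entropy vanishes. Our proofs do not use the results of \cite{DS18,Hua24,Shm26,OAI26,CCM26}.

\subsection{Notation}

We write $x\cdot y$ and $|x|$ for the Euclidean inner product and norm, and reserve $\la\cdot\ra$ for Gibbs and posterior averages. The variables $Z,Z'$ are independent standard gaussians, and $\gamma$ is standard gaussian measure in the relevant dimension. We write $\tnh,\ch,\sh$ for the hyperbolic functions, $\cH$ for the binary entropy, and $\KL$ for relative entropy. Scalar functions act on vectors coordinatewise. The limit $N\to\infty$ is always taken first, and ``with high probability'' means with probability $1-o_N(1)$. Constants $c,C>0$ do not depend on $N$ and may change between lines.

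\section{Further background and proof outline}
\label{sec:outline}

This section is informal. We describe the lower bound in \S\ref{subsec:o-amp}--\ref{subsec:o-scalar} and the remaining steps in \S\ref{subsec:o-upper}.

\subsection{Conditioning on AMP}
\label{subsec:o-amp}

The solution set has a macroscopic random barycenter, and this defeats the plain moment method. Following \cite{Bol19,DS18,BNSX22}, we condition on many steps of \textbf{approximate message passing} (AMP). This produces a magnetization $m_i$ for each spin and an effective margin $u_a$ for each constraint, and leaves an essentially fresh gaussian matrix $W$.

The spins with means $m_i$ have some entropy $Nh_0$. For such a configuration to be a solution, the normalized field $(W(x-m))_a$ should look like a gaussian conditioned to exceed $u_a$ and then centered. This costs relative entropy $K(u_a)$, for an explicit function $K$, and the total cost is some $NK_0$. The Gardner formula equals $h_0-K_0$. We must therefore show that the expected number of such configurations is essentially attained whenever $K_0<h_0$.

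\subsection{Relative entropy of a planted model}

Ding and Sun do this by a second moment computation. We instead plant a configuration $x^*$ and show that the resulting law of $W$ has relative entropy $o(N)$ with respect to gaussian measure. Events that are likely in the planted model then have probability $e^{-o(N)}$ in the true model, and concentration of the free energy finishes the argument. Planting a solution originates in \cite{AC08}, and the use of relative entropy to compare the two models follows \cite{CKPZ18}. This differs from the model of \cite{Hua24}, which plants a TAP fixed point.

The planted model is a Bayesian inference problem, close to the generalized linear models solved in \cite{BKMMZ19}. We reveal the rows of $W$ one at a time, together with a gaussian observation of $x^*$ of strength $s$. The relative entropy is approximately a subsolution of a Hamilton--Jacobi equation in the number of rows and $s$, as in Mourrat's approach to inference \cite{Mou21a}. It suffices to exhibit a supersolution that vanishes at $s=0$.

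\subsection{Two scalar inequalities}
\label{subsec:o-scalar}

Suppose the posterior overlap with $x^*$ is $\lambda\in[0,1]$. We show that a new row with margin $u$ then adds at most $K(u)\theta(\lambda)$ to the relative entropy, where
\begin{equation}
\label{eq:theta}
 \theta(\lambda)=3-2\lambda-3(1-\lambda)^{2/3}.
\end{equation}
This function is continuous and increasing on $[0,1]$, with $\theta(0)=0$ and $\theta(1)=1$. A second estimate says, in dual form, that achieving overlap $\lambda$ requires information at least $h_0\theta(\lambda)$ per spin. The same function $\theta$ serves on both sides and for all parameters. Thus a positive overlap is unprofitable whenever $K_0<h_0$, and the supersolution can be written down explicitly. The same inequalities give the stability condition under which AMP converges.

\subsection{Upper bound, hard constraints and general disorder}
\label{subsec:o-upper}

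For the upper bound we interpolate, and maximize over the strength of a random external field. As in Mourrat's contact point method \cite{Mou21b}, the field term concentrates at a maximizer, which gives Ghirlanda--Guerra identities \cite{GG98}. Two of these identities already show that the spin overlap and the constraint overlap are nonnegatively correlated, and this is the sign that the interpolation needs.

Both bounds are proved for gaussian disorder and soft constraints. We remove these restrictions by Lindeberg's method and an estimate on the effect of adding one constraint, in the spirit of \cite{Tal99,Tal11,Xu21,NS23}.

\section{Formal statement of results}
\label{sec:results}

Here we state Theorem~\ref{thm:main} and derive it from three propositions, which are proved in the rest of the paper.

\subsection{Krauth--M\'ezard threshold}
\label{subsec:km}

We use the notation of \cite{Hua24}. Let $\varphi$ be the standard gaussian density, $\Psi(u)=\PP(Z\ge u)$, and $\cE=\varphi/\Psi$. Since $\cE(u)=\E[Z\mid Z\ge u]$, one has
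\begin{equation}
\label{eq:mills-basic}
 \cE'(u)=\cE(u)(\cE(u)-u)=1-\Var(Z\mid Z\ge u)\in(0,1).
\end{equation}
For $q\in[0,1)$ and $\psi\ge0$, set
\[
 F_{1-q}(x)=\frac1{\sqrt{1-q}}\,\cE\Big(\frac{\kappa-x}{\sqrt{1-q}}\Big),\qquad
 P(\psi)=\E\tnh^2(\sqrt\psi Z),\qquad
 R_\alpha(q)=\alpha\E F_{1-q}(\sqrt qZ)^2.
\]
A \textbf{fixed point} at density $\alpha>0$ is a pair $(q,\psi)$ with $q=P(\psi)$ and $\psi=R_\alpha(q)$. Necessarily $\psi>0$ and $0<q<1$. The Gardner free energy is
\[
 \sG(\alpha,q,\psi)=-\frac{(1-q)\psi}2+\E\log2\ch(\sqrt\psi Z)+\alpha\sV(q),\qquad
 \sV(q)=\E\log\Psi\Big(\frac{\kappa-\sqrt qZ}{\sqrt{1-q}}\Big).
\]
To avoid any assumption on uniqueness of fixed points, we define the prediction variationally. Let
\begin{gather*}
 \sS(q)=\sup_{\psi\ge0}\Big\{\E\log2\ch(\sqrt\psi Z)-\frac{(1-q)\psi}2\Big\},\\
 \sG_\star(\alpha)=\inf_{0\le q<1}\{\sS(q)+\alpha\sV(q)\},\qquad
 \alpha_\star=\alpha_\star(\kappa)=\inf_{0\le q<1}\frac{\sS(q)}{|\sV(q)|}.
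\end{gather*}

\begin{lem}
\label{lem:km}
We have $0<\alpha_\star<\infty$, and $\sG_\star(\alpha)<0$ for $\alpha>\alpha_\star$. Every fixed point satisfies $\sG(\alpha,q,\psi)=\sS(q)+\alpha\sV(q)$. For $0<\alpha<\alpha_\star$, there is a fixed point with $\sG(\alpha,q,\psi)=\sG_\star(\alpha)>0$.
\end{lem}

\begin{proof}
Since $\log2\ch y\ge|y|$, we have $\sS(q)\ge1/(\pi(1-q))$. Since $-\log\Psi(u)\le C(1+u^2)$, we have $|\sV(q)|\le C/(1-q)$. Hence $\alpha_\star>0$. Jensen's inequality gives $\sV(q)\le\log\Psi(\kappa)<0$. Taking $q=0$ shows $\alpha_\star<\infty$, and the claim for $\alpha>\alpha_\star$ is immediate.

The derivative of $\E\log2\ch(\sqrt\psi Z)$ is $(1-P(\psi))/2$, and $P$ is an increasing bijection from $[0,\infty)$ to $[0,1)$. So the supremum defining $\sS(q)$ is attained at $\psi=P^{-1}(q)$. This proves the claim about fixed points, and shows that $\sS'(q)=P^{-1}(q)/2$. The heat equation gives $\alpha\sV'(q)=-R_\alpha(q)/2$.

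For $\alpha<\alpha_\star$, we have $\sS(q)+\alpha\sV(q)\ge(\alpha_\star-\alpha)|\sV(q)|$. The right side is positive, and diverges as $q\uparrow1$ by Fatou's lemma. So the infimum $\sG_\star(\alpha)$ is positive and attained. The derivative at $q=0$ is $-R_\alpha(0)/2<0$. Thus a minimizer $q$ is interior and satisfies $P^{-1}(q)=R_\alpha(q)$.
\end{proof}

\subsection{Main result}

Let $M=\lfloor\alpha N\rfloor$, let $G\in\R^{M\times N}$ have rows $g^1,\ldots,g^M$, and let $Z_N=|S_N^M|$.

\begin{thm}[Main result]
\label{thm:main}
Let $\kappa\in\R$, and let the entries of $G$ be i.i.d.\ with mean $0$ and variance $1$.
\begin{enumerate}[label=(\alph*)]
\item If $\alpha>\alpha_\star$, then $Z_N=0$ with high probability.
\item If $0<\alpha<\alpha_\star$, then $\frac1N\log Z_N\to\sG_\star(\alpha)>0$ in probability.
\item We have $\sG_\star(\alpha_\star)=0$. A fixed point with $\sG(\alpha,q,\psi)>0$ exists if and only if $\alpha<\alpha_\star$, and every such fixed point has $\sG(\alpha,q,\psi)=\sG_\star(\alpha)$.
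\end{enumerate}
\end{thm}

\begin{rmk}
Part (c) shows that $\alpha_\star$ is the zero-entropy threshold of \cite{KM89}. In \cite{DS18,Hua24}, the threshold is defined as the density where $\sG$ changes sign from positive to negative along a branch of fixed points, under a condition that ensures such a branch exists. Whenever that definition applies, it agrees with ours. Indeed, a fixed point with $\sG>0$ forces $\alpha<\alpha_\star$ by (c), and one with $\sG<0$ forces $\alpha>\alpha_\star$ by Lemma~\ref{lem:km}. In particular our $\alpha_\star(0)$ is their constant $0.833\ldots$.
\end{rmk}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix a smooth nondecreasing $\omega:\R\to[0,1]$ that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and equals $1$ on $[1,\infty)$. For $\beta>0$, define
\[
 \chi_\beta(w)=e^{-\beta\omega(\kappa-w)},\qquad
 Z_{N,\beta}=\sum_{x\in\Sigma_N}\prod_{a=1}^M\chi_\beta\Big(\frac{g^a\cdot x}{\sqrt N}\Big),\qquad
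 \sV_\beta(q)=\E\log\E_{Z'}\chi_\beta(\sqrt qZ+\sqrt{1-q}\,Z').
\]
As $\beta\uparrow\infty$, we have $\chi_\beta\downarrow\one_{[\kappa,\infty)}$, and so $\sV_\beta(q)\downarrow\sV(q)$. Also $Z_N\le Z_{N,\beta}$. Let $p_{N,\beta}$ denote the value of $\frac1N\E\log Z_{N,\beta}$ for \emph{gaussian} disorder. Each row of $G$ affects $\log Z_{N,\beta}$ by at most $\beta$. For any disorder law, the bounded differences inequality therefore gives
\begin{equation}
\label{eq:mcdiarmid}
 \PP\big(|\log Z_{N,\beta}-\E\log Z_{N,\beta}|\ge\eps N\big)\le2e^{-2\eps^2N/(\alpha\beta^2)}.
\end{equation}

\begin{ppn}[Proved in \S\ref{sec:scalar}--\ref{sec:entropy}]
\label{ppn:lower}
If $(q,\psi)$ is a fixed point at density $\alpha$ with $\sG(\alpha,q,\psi)>0$, then $\liminf_Np_{N,\beta}\ge\sG(\alpha,q,\psi)$ for every $\beta>0$.
\end{ppn}

\begin{ppn}[Proved in \S\ref{sec:upper}]
\label{ppn:upper}
For all $\alpha,\beta>0$ and $q\in[0,1)$, $\limsup_Np_{N,\beta}\le\sS(q)+\alpha\sV_\beta(q)$.
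\end{ppn}

Write $\log_\delta X=\max(\log X,\delta N)$.

\begin{ppn}[Proved in Appendix~\ref{app:hard}]
\label{ppn:hard}
For any disorder law with mean $0$ and variance $1$, and any $\alpha,\delta>0$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item For each $\beta>0$, $\frac1N\log Z_{N,\beta}-p_{N,\beta}\to0$ in probability.
\item $\lim_{\beta\to\infty}\limsup_N\frac1N\E[\log_\delta Z_{N,\beta}-\log_\delta Z_N]=0$.
\item There is $C_\delta$ such that $\E\log_\delta|S_N^j|-\E\log_\delta|S_N^{j+1}|\le C_\delta$ for all $j,N$.
\end{enumerate}
\end{ppn}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{ppn:upper} and \ref{ppn:hard}(a) show that for any real $b>\sG_\star(\alpha)$, we have $Z_N\le e^{bN}$ with high probability: choose $q$ and then $\beta$ so that $\sS(q)+\alpha\sV_\beta(q)<b$. If $\alpha>\alpha_\star$ we may take $b<0$, which proves (a).

Let $\alpha<\alpha_\star$, $\delta=\sG_\star(\alpha)/2$ and $0<\eps<\delta/2$. By Lemma~\ref{lem:km} and Propositions~\ref{ppn:lower} and \ref{ppn:hard}(a), for each $\beta$ we have $\log Z_{N,\beta}\ge N(\sG_\star(\alpha)-\eps)$ with high probability. Markov's inequality gives
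\[
 \PP\big(\log_\delta Z_N<N(\sG_\star(\alpha)-2\eps)\big)\le o_N(1)+\frac{\E[\log_\delta Z_{N,\beta}-\log_\delta Z_N]}{\eps N}.
\]
Let $N\to\infty$ and then $\beta\to\infty$, using Proposition~\ref{ppn:hard}(b). Since $\sG_\star(\alpha)-2\eps>\delta$, the truncation can be dropped. Together with the upper bound above, this proves (b).

By definition, $\sG_\star$ is nonincreasing and $\sG_\star(\alpha_\star)\ge0$. Suppose $\sG_\star(\alpha_\star)=2\delta>0$. Then $\lim_N\frac1N\E\log_\delta Z_N$ is at least $2\delta$ for all $\alpha<\alpha_\star$ by (b), and equals $\delta$ for all $\alpha>\alpha_\star$ by (a). This contradicts Proposition~\ref{ppn:hard}(c), so $\sG_\star(\alpha_\star)=0$.

Finally, let $(q,\psi)$ be a fixed point with $\sG(\alpha,q,\psi)>0$. Propositions~\ref{ppn:lower} and \ref{ppn:upper} give $\sG(\alpha,q,\psi)\le\sG_\star(\alpha)$, and Lemma~\ref{lem:km} gives the reverse inequality. Then $\sG_\star(\alpha)>0$, so $\alpha<\alpha_\star$. Existence for $\alpha<\alpha_\star$ is part of Lemma~\ref{lem:km}.
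\end{proof}

\section{Scalar inequalities}
\label{sec:scalar}

Throughout \S\ref{sec:scalar}--\ref{sec:entropy}, the disorder is gaussian and $(q,\psi)$ is a fixed point with $\sG(\alpha,q,\psi)>0$. Put
\[
 v=1-q,\qquad F=F_{1-q},\qquad H=\sqrt\psi Z,\qquad U=\frac{\kappa-\sqrt qZ}{\sqrt v}.
\]
Define
\[
 \fs(y)=\cH\Big(\frac{1+\tnh y}2\Big)=\log2\ch y-y\tnh y,\qquad K(u)=-\log\Psi(u)-\tfrac12\cE(u)^2,
\]
and let $h_0=\E\fs(H)$ and $K_0=\alpha\E K(U)$. The fixed point equations say that $\E\tnh'(H)=v$ and $\alpha\E\cE(U)^2=v\psi$. Integration by parts gives $\E[H\tnh H]=v\psi$. Hence
\begin{equation}
\label{eq:G-split}
 h_0-K_0=\sG(\alpha,q,\psi)>0.
\end{equation}

\subsection{One constraint}

\begin{lem}
\label{lem:mills}
For all $u\in\R$, $\cE'(u)^2\le\frac43K(u)$.
\end{lem}

\begin{proof}
Let $b=\cE'(u)\in(0,1)$ and $d=\cE(u)-u>0$. By \eqref{eq:mills-basic},
\[
 b=\cE d,\qquad d'=-(1-b),\qquad b'=\cE\big(d^2-(1-b)\big),\qquad K'=\cE(1-b).
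\]
Therefore
\[
 \big(\tfrac43K-b^2\big)'=\tfrac23\cE Q,\qquad\text{where}\quad Q=(1-b)(3b+2)-3bd^2.
\]
Both $K$ and $b$ vanish as $u\to-\infty$, so it is enough to prove $Q>0$. We have
\[
 Q'=(1-6b-3d^2)b'+6bd(1-b).
\]
At a zero of $Q$, we have $3d^2=(1-b)(3b+2)/b$ and $b'=2(1-b)/(3d)$. At such a point,
\[
 Q'=\frac{2(1-b)}{3d}\big(1-6b+3d^2(3b-1)\big)=\frac{2(1-b)}{3bd}\,(6b-9b^3-2)<0,
\]
because the maximum of $6b-9b^3$ on $[0,1]$ is $4\sqrt2/3<2$. So if $Q(u_0)\le0$, then $Q<0$ on $(u_0,\infty)$.

On the other hand, $d$ and $1-b$ are the mean and variance of $Z-u$ given $Z\ge u$. As $u\to+\infty$, the conditional law of $u(Z-u)$ converges to the standard exponential law, with all moments. Thus $ud\to1$ and $u^2(1-b)\to1$, so $u^2Q\to2$. Hence no such $u_0$ exists.
\end{proof}

The law of $Z-\cE(u)$ given $Z\ge u$ has mean $0$ and variance less than $1$. Its density with respect to $\gamma$ is
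\begin{equation}
\label{eq:Lu}
 L_u(z)=\frac{\one\{z\ge u-\cE(u)\}}{\Psi(u)}\exp\Big(-\cE(u)z-\frac{\cE(u)^2}2\Big),
\end{equation}
and $\int L_u\log L_u\,\de\gamma=K(u)$. For a bounded density $L$ and $\lambda\in[0,1]$, define
\[
 I_L(\lambda)=\int L^\lambda\log L^\lambda\,\de\gamma,\qquad L^\lambda(z)=\E L(\sqrt\lambda z+\sqrt{1-\lambda}\,Z').
\]

\begin{ppn}
\label{ppn:row-curve}
For all $u\in\R$ and $\lambda\in[0,1]$, $I_{L_u}(\lambda)\le K(u)\theta(\lambda)$, where $\theta$ is given by \eqref{eq:theta}.
\end{ppn}

\begin{proof}
Write $I=I_{L_u}$. There is equality at $\lambda=0$ and $\lambda=1$. Let $B$ be a Brownian motion conditioned on $B_1\ge u$. For $t<1$, set
\[
 U_t=\frac{u-B_t}{\sqrt{1-t}},\qquad a_t=\frac{\cE(U_t)}{\sqrt{1-t}}.
\]
The density of $B_t$ with respect to $\cN(0,t)$ is $\Psi(U_t)/\Psi(u)$, and $\de B_t=a_t\,\de t+\de\widetilde B_t$ for a standard Brownian motion $\widetilde B$. It\^o's formula gives
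\begin{equation}
\label{eq:ito-row}
 \de\log\Psi(U_t)=\tfrac12a_t^2\,\de t+a_t\,\de\widetilde B_t,\qquad
 \de a_t=-\frac{\cE'(U_t)}{1-t}\,\de\widetilde B_t.
\end{equation}
The stochastic integrals are martingales on $[0,1)$, since the integrands grow at most linearly in $B_t$.

The process $B_t-tB_1$ is a Brownian bridge independent of $B_1$, and $B_1-\cE(u)$ has density $L_u$. So $(B_t-t\cE(u))/\sqrt t$ has density $(L_u)^t$ with respect to $\gamma$. Using $\E B_t=t\cE(u)$, we obtain
\[
 I(t)=\E\log\Psi(U_t)-\log\Psi(u)-\tfrac t2\cE(u)^2.
\]
By \eqref{eq:ito-row},
\[
 I'(t)=\tfrac12\big(\E a_t^2-\cE(u)^2\big),\qquad I''(t)=\frac{\E\cE'(U_t)^2}{2(1-t)^2}.
\]
Let $k(t)=\E K(U_t)=-\E\log\Psi(U_t)-\frac{1-t}2\E a_t^2$. The last two displays show that
\[
 k(t)=K(u)-I(t)-(1-t)I'(t),\qquad k'(t)=-\frac{\E\cE'(U_t)^2}{2(1-t)}\ge-\frac{2k(t)}{3(1-t)},
\]
where the inequality is Lemma~\ref{lem:mills}. Hence $k(t)\ge K(u)(1-t)^{2/3}$, and
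\[
 \frac{\de}{\de t}\,\frac{K(u)-I(t)}{1-t}=\frac{k(t)}{(1-t)^2}\ge K(u)(1-t)^{-4/3}.
\]
Integrating over $[0,\lambda]$ gives $K(u)-I(\lambda)\ge K(u)\big(3(1-\lambda)^{2/3}-2(1-\lambda)\big)$, which is the claim.
\end{proof}

\subsection{One spin}

Call a function on $\R$ \textbf{unimodal} if it is nonnegative, even, and nonincreasing on $[0,\infty)$.

\begin{lem}
\label{lem:spin}
If $Y$ has Lebesgue density $\ch(y)\varrho(y)$ with $\varrho$ unimodal, then
\[
 \tfrac43\,\E[\fs(Y)]\;\E[\tnh'(Y)^2]\le\E[\tnh'(Y)]^2.
\]
\end{lem}

\begin{proof}
Let $g=2\tnh'-(\tnh')^2-\frac43\fs$. By the AM--GM inequality, it suffices to prove $\E g(Y)\ge0$. As a function of $m=\tnh|y|$, $g$ equals
\[
 \tilde g(m)=1-m^4-\tfrac43\cH\Big(\frac{1+m}2\Big),\qquad\text{and}\qquad
 \frac{\tilde g'(m)}{m^3}=\frac43\sum_{j\ge0}\frac{m^{2j-2}}{2j+1}-4.
\]
The last expression is strictly convex on $(0,1)$ and tends to $+\infty$ at both endpoints. It is negative somewhere, since $\tilde g(0)=1-\frac43\log2>0=\tilde g(1)$. So $\tilde g$ first increases, then decreases, and then increases to $0$. Consequently there is $y_0>0$ such that $g(y)\ge0$ for $|y|\le y_0$ and $g(y)\le0$ for $|y|\ge y_0$. It follows that
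\[
 \E g(Y)\ge\varrho(y_0)\int_\R g(y)\ch y\,\de y.
\]
Now $\int\ch^{-1}=\pi$ and $\int\ch^{-3}=\pi/2$, where the exponents denote powers. Since $\fs'(y)=-y/\ch^2y$, two integrations by parts give $\int\fs\ch=\int y\sh y/\ch^2y\,\de y=\pi$. Thus $\int g\ch=2\pi-\frac\pi2-\frac{4\pi}3=\frac\pi6>0$.
\end{proof}

For $m\in[-1,1]$ and $s\ge0$, let $\mathfrak h(m,s)$ be the conditional entropy of a sign $x$ with mean $m$ given $\sqrt s\,x+Z'$. This function is jointly continuous. Let $h(s)=\E\mathfrak h(\tnh H,s)$, so that $h(0)=h_0$.

\begin{ppn}
\label{ppn:spin-curve}
For all $s\ge0$, $h(s/v)\le h_0^3/(h_0+s/4)^2$.
\end{ppn}

\begin{proof}
Given $H$, let $x$ be a sign with mean $\tnh H$. Let $H_s=H+sx+B_s$ for an independent Brownian motion $B$. The conditional mean of $x$ given $(H_r)_{r\le s}$ is $\tnh H_s$. So $h(s)=\E\fs(H_s)$, and $H_s$ is a diffusion with generator $\frac12\partial^2+\tnh\cdot\,\partial$. This generator maps $\fs$ to $-\frac12\tnh'$, and maps $\tnh'$ to $-(\tnh')^2$. Hence
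\[
 h'(s)=-\tfrac12\E\tnh'(H_s),\qquad h''(s)=\tfrac12\E\tnh'(H_s)^2.
\]
(The first identity is the I-MMSE relation \cite{GSV05}.) Let $\varphi_s$ be the $\cN(0,s)$ density. Summing over $x$ shows that $H_s$ has density
\[
 e^{-s/2}\ch(y)\,\big((\varphi_\psi/\ch)*\varphi_s\big)(y).
\]
A convolution of unimodal functions is unimodal, as one sees by writing each as a mixture of indicators of centered intervals. So Lemma~\ref{lem:spin} applies and gives $hh''\le\frac32(h')^2$. This says that $h^{-1/2}$ is convex. Since $h'(0)=-v/2$, the tangent line at $0$ gives $h(s)^{-1/2}\ge h_0^{-1/2}(1+vs/(4h_0))$.
\end{proof}

The next bound gives the stability condition assumed in \cite[Condition 3.3]{Hua24}.

\begin{cor}
\label{cor:AT}
We have $\alpha\,\E[\tnh'(H)^2]\,\E[F'(\sqrt qZ)^2]\le K_0/h_0<1$.
\end{cor}

\begin{proof}
Lemma~\ref{lem:mills} gives $\alpha\E F'(\sqrt qZ)^2=\alpha v^{-2}\E\cE'(U)^2\le\frac43K_0/v^2$. Lemma~\ref{lem:spin} with $Y=H$ gives $\frac43\E\tnh'(H)^2\le v^2/h_0$. Multiply these bounds and use \eqref{eq:G-split}.
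\end{proof}

\section{Reduction to a planted model}
\label{sec:reduction}

In this section we prove Proposition~\ref{ppn:lower}, assuming the relative entropy estimate of Proposition~\ref{ppn:entropy}.

\subsection{Analysis of AMP}

Let $d_0=\alpha\E F'(\sqrt qZ)$. Starting from $n^{-1}=0\in\R^M$ and $m^0=\sqrt q\,\one\in\R^N$, define
\begin{equation}
\label{eq:amp}
 \hat h^k=\frac{Gm^k}{\sqrt N}-vn^{k-1},\quad n^k=F(\hat h^k),\qquad
 \dot h^{k+1}=\frac{G^\top n^k}{\sqrt N}-d_0m^k,\quad m^{k+1}=\tnh(\dot h^{k+1}).
\end{equation}
For $t\in[0,\psi]$, let $\bar P(t)=\E[\tnh X\tnh X']$, where $X,X'$ are centered jointly gaussian with variance $\psi$ and covariance $t$. For $t\in[0,q]$, let $\bar R(t)=\alpha\E[F(X)F(X')]$, where now the variance is $q$. Set $\bar q_0=0$, $\bar\psi_{k+1}=\bar R(\bar q_k)$, and $\bar q_k=\bar P(\bar\psi_k)$ for $k\ge1$.

The nonlinearities are Lipschitz by \eqref{eq:mills-basic}. The state evolution theorem \cite{Bol14,BM11,BMN20} therefore applies, and we use the following consequence of it.

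\begin{ppn}[State evolution]
\label{ppn:se}
Fix $k\ge1$. As $N\to\infty$, the empirical laws of the coordinates of $\dot h^k$ and $\hat h^k$ converge in probability, in the $2$-Wasserstein distance, to $\cN(0,\psi)$ and $\cN(0,q)$ respectively. Moreover $|n^k-n^{k-1}|^2/N\to2(\psi-\bar\psi_k)$ in probability.
\end{ppn}

\begin{lem}
\label{lem:amp-conv}
As $k\to\infty$, $\bar\psi_k\to\psi$.
\end{lem}

\begin{proof}
We use the standard convexity argument, as in \cite{Bol14,Hua24}. By Hermite expansion, $\bar P$ and $\bar R$ are power series with nonnegative coefficients. So $T=\bar P\circ\bar R$ is a convex increasing map of $[0,q]$ into itself, with $T(q)=q$. Gaussian integration by parts identifies $T'(q)$ with the left side of Corollary~\ref{cor:AT}, so $T'(q)<1$. By convexity, $0\le q-\bar q_{k+1}\le T'(q)(q-\bar q_k)$. Thus $\bar q_k\to q$ and $\bar\psi_k\to\bar R(q)=\psi$.
\end{proof}

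\subsection{The planted model}
\label{subsec:planted}

Consider deterministic vectors $m\in[-1,1]^N$ and $u\in\R^M$, depending on $N$, such that
\begin{equation}
\label{eq:profile}
 \frac1N\sum_{i}\delta_{m_i}\to\mathrm{Law}(\tnh H),\qquad
 \frac1M\sum_a\delta_{u_a}\to\mathrm{Law}(U)\qquad\text{in $2$-Wasserstein distance}.
\end{equation}

We first define the prior. Sort the coordinates by the value of $m_i$, and split them into consecutive blocks of sizes between $\sqrt N$ and $3\sqrt N$. For each block $B$, choose a value $s_B$ attainable by a sum of $|B|$ signs, with $|s_B-\sum_{i\in B}m_i|\le1$. Let
\[
 \cX=\Big\{x\in\Sigma_N:\sum_{i\in B}x_i=s_B\text{ for every block }B\Big\},\qquad\bar m_i=\frac{s_B}{|B|}\quad(i\in B).
\]
The oscillations of $m$ on the blocks sum to at most $2$, so $\sum_i|\bar m_i-m_i|=O(\sqrt N)$. With Stirling's formula, this gives
\begin{equation}
\label{eq:blocks}
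 |\bar m-m|^2=O(\sqrt N),\qquad\frac1N\log|\cX|\to h_0,\qquad v_N:=1-\frac{|\bar m|^2}N\to v.
\end{equation}
Every $x\in\cX$ has $x\cdot\bar m=|\bar m|^2$. Hence
\[
 \sigma(x)=\frac{x-\bar m}{\sqrt{Nv_N}}
\]
is a unit vector. A uniform element of $\cX$ has mean $\bar m$. Its covariance is block diagonal, with eigenvalues $0$ and $(1-\bar m_i^2)|B|/(|B|-1)$ on block $B$, so it is at most $2I_N$.

Next, fix $\eta\in(0,1)$. Recalling \eqref{eq:Lu}, set
\[
 (L_a,K_a)=\begin{cases}\big((1-\eta)L_{u_a}+\eta,\ K(u_a)\big)&\text{if }|u_a|\le1/\eta,\\(1,\ 0)&\text{otherwise.}\end{cases}
\]
Each $L_a$ is the density, with respect to $\gamma$, of a law with mean $0$ and variance at most $1$. It satisfies $\eta\le L_a\le C_\eta$, and $K_a\le C_\eta$. Proposition~\ref{ppn:row-curve} and convexity of $x\log x$ give the first bound below. The second follows from \eqref{eq:profile}, because $0\le K(u)\le C(1+u^2)$.
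\begin{equation}
\label{eq:La}
 I_{L_a}(\lambda)\le K_a\theta(\lambda),\qquad\frac1N\sum_{a=1}^MK_a\le K_0+o_N(1).
\end{equation}

\begin{dfn}
Under $\PP_\Pl$, let $x^*$ be uniform on $\cX$ and put $\sigma^*=\sigma(x^*)$. Given $x^*$, the rows $w^1,\ldots,w^M$ of $W\in\R^{M\times N}$ are independent, and $w^a$ has density $w\mapsto L_a(w\cdot\sigma^*)$ with respect to $\gamma$. Let $\pi$ denote the marginal law of $W$.
\end{dfn}

Thus $\xi=W\sigma^*$ is independent of $x^*$ and has independent coordinates with densities $L_a$. In the directions orthogonal to $\sigma^*$, the matrix $W$ is standard gaussian.

\begin{ppn}[Proved in \S\ref{sec:entropy}]
\label{ppn:entropy}
For every $\eta$, and all $m,u$ satisfying \eqref{eq:profile}, $\KL(\pi\,\|\,\gamma)=o(N)$.
\end{ppn}

\subsection{Proof of Proposition~\ref{ppn:lower}}

Fix $\beta,\eps>0$. We will take $k$ large and $\eta$ small depending on these.

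\smallskip\noindent\emph{Step 1: conditioning.}
Let $\DATA$ consist of $Gm^0,G^\top n^0,\ldots,G^\top n^{k-1},Gm^k$. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto the spans of $m^0,\ldots,m^k$ and of $n^0,\ldots,n^{k-1}$. Each vector to which $G$ or $G^\top$ is applied is determined by the earlier observations. By successive gaussian conditioning, given $\DATA$ we may therefore write
\begin{equation}
\label{eq:cond}
 G=\bar G+(I-\Pi')W(I-\Pi),\qquad W\sim\gamma.
\end{equation}
Here $\bar G=G-(I-\Pi')G(I-\Pi)$ is a function of $\DATA$. It has rank at most $2k+1$, and $\|\bar G\|_\op\le2\|G\|_\op$. Put
\[
 m=m^k,\qquad u=(\kappa\one-\hat h^k)/\sqrt v,\qquad\text{so that}\quad vn^k=\sqrt v\,\cE(u).
\]
By Proposition~\ref{ppn:se}, there are $\DATA$-measurable events of probability $1-o_N(1)$ on which \eqref{eq:profile} holds with deterministic errors tending to zero, $\|\bar G\|_\op\le C\sqrt N$, and $|n^k-n^{k-1}|^2/N\le2(\psi-\bar\psi_k)+o_N(1)$. Fix any sequence of realizations of $\DATA$ in these events, and regard $G$ as the function \eqref{eq:cond} of $W$.

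\smallskip\noindent\emph{Step 2: the planted point is nearly a solution.}
Sample $(x^*,W)$ from $\PP_\Pl$, and let $y=x^*-\bar m$. Then
\[
 Gx^*=Gm+Wy+\big[G(\bar m-m)+\bar Gy-\Pi'Wy-(I-\Pi')W\Pi y\big].
\]
The matrix $W$ is the sum of $\xi(\sigma^*)^\top$ and a projected gaussian matrix. So $\|W\|_\op$ and $\|G\|_\op$ are $O(\sqrt N)$ with high probability. Moreover $Wy=\sqrt{Nv_N}\,\xi$, and the covariance bounds for $y$ and $\xi$ give
\[
 \E_\Pl|\bar Gy|^2\le2(2k+1)\|\bar G\|_\op^2,\qquad\E_\Pl|\Pi y|^2\le2(k+1),\qquad\E_\Pl|\Pi'\xi|^2\le k.
\]
Together with \eqref{eq:blocks}, this shows that the bracket has norm $o(N)$ in probability. Also $Gm=\bar Gm=\sqrt N(\hat h^k+vn^{k-1})$. Hence
\[
 \frac{Gx^*}{\sqrt N}=\kappa\one+\sqrt v\,\big(\xi+\cE(u)-u\big)+v(n^{k-1}-n^k)+e,
\]
where $|e|/\sqrt N\to0$ in probability. If $|u_a|\le1/\eta$, then $\xi_a+\cE(u_a)-u_a\ge0$ with probability at least $1-\eta$, by \eqref{eq:Lu}. The function $\omega$ is Lipschitz, bounded by $1$, and zero on $(-\infty,0]$. So with high probability,
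\[
 -\frac1N\sum_a\log\chi_\beta\Big(\frac{g^a\cdot x^*}{\sqrt N}\Big)\le C\beta\Big(\eta+\PP(|U|>1/\eta)+\sqrt{\psi-\bar\psi_k}\Big)+o_N(1),
\]
with $C$ independent of $k$ and $\eta$. By Lemma~\ref{lem:amp-conv}, we may choose $k$ and $\eta$ so that the right side is less than $\eps$.

Let $\cA(W)$ be the set of $x\in\cX$ satisfying
\[
 \sum_a\log\chi_\beta\Big(\frac{g^a\cdot x}{\sqrt N}\Big)\ge-\eps N,\qquad\sum_a\log L_a(w^a\cdot\sigma(x))\le(K_0+\eps)N.
\]
The variables $\log L_a(\xi_a)$ are independent and bounded, with means $I_{L_a}(1)\le K_a$. By \eqref{eq:La} and the above, $\PP_\Pl(x^*\in\cA(W))\to1$.

\smallskip\noindent\emph{Step 3: change of measure.}
Define
\[
 J(W)=\frac1{|\cX|}\sum_{x\in\cA(W)}\prod_aL_a(w^a\cdot\sigma(x)).
\]
By definition of the planted model,
\[
 \PP_\Pl\big(x^*\in\cA(W),\ J(W)<\tfrac14\big)=\int J\one\{J<\tfrac14\}\,\de\gamma\le\tfrac14.
\]
So the event $A=\{J\ge\frac14\}$ has $\pi(A)\ge\frac12$ for large $N$. The data processing inequality gives $\pi(A)\log(1/\gamma(A))\le\KL(\pi\,\|\,\gamma)+\log2$. By Proposition~\ref{ppn:entropy}, $\gamma(A)\ge e^{-o(N)}$.

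On $A$ we have $|\cA(W)|\ge\frac14|\cX|e^{-(K_0+\eps)N}$. By \eqref{eq:blocks}, for large $N$ this implies
\[
 \log Z_{N,\beta}\ge\log|\cA(W)|-\eps N\ge(h_0-K_0-3\eps)N.
\]
The sequence of realizations in Step 1 was arbitrary, so the last inequality holds with unconditional probability at least $e^{-o(N)}$. Comparing with \eqref{eq:mcdiarmid} gives $\liminf_Np_{N,\beta}\ge h_0-K_0-3\eps$. Now let $\eps\to0$ and use \eqref{eq:G-split}. \qed

\section{Relative entropy of the planted model}
\label{sec:entropy}

In this section we prove Proposition~\ref{ppn:entropy}. All expectations are under $\PP_\Pl$, and constants may depend on $\eta$.

\subsection{Adding a gaussian observation}

Let $Y_s=s\sqrt N\sigma^*+B_s$, where $B$ is an independent Brownian motion in $\R^N$. Let $\cG_{j,s}$ be the $\sigma$-field generated by $w^1,\ldots,w^j$ and $(Y_r)_{r\le s}$. The log-likelihood ratio of these observations, against independent gaussian rows and Brownian motion, is
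\[
 \ell_j(s)=\log\frac1{|\cX|}\sum_{x\in\cX}\exp\Big(\sqrt N\sigma(x)\cdot Y_s-\frac{Ns}2\Big)\prod_{a\le j}L_a(w^a\cdot\sigma(x)).
\]
Put $\cF_j(s)=\frac1N\E\ell_j(s)$. Our goal is to show that $\cF_M(0)=\frac1N\KL(\pi\,\|\,\gamma)$ tends to $0$.

Let $\la\cdot\ra_{j,s}$ denote the posterior average over $\sigma=\sigma(x)$ given $\cG_{j,s}$, and set
\[
 a_{j,s}=\la\sigma\ra_{j,s}=\E[\sigma^*\mid\cG_{j,s}],\qquad\Lambda_{j,s}=|a_{j,s}|^2,\qquad\lambda_j(s)=\E\Lambda_{j,s}\in[0,1].
\]
By Jensen's inequality, $\lambda_j(s)$ is nondecreasing in both $j$ and $s$. The innovation process $\widetilde B_s=Y_s-\sqrt N\int_0^sa_{j,r}\,\de r$ is a Brownian motion in the filtration $(\cG_{j,s})_{s\ge0}$. It\^o's formula gives
\begin{equation}
\label{eq:ito-ll}
 \de\ell_j(s)=\frac N2\Lambda_{j,s}\,\de s+\sqrt N\,a_{j,s}\cdot\de\widetilde B_s,\qquad\text{so}\qquad\cF_j'(s)=\frac{\lambda_j(s)}2.
\end{equation}

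We also have
\begin{equation}
\label{eq:var-ll}
 \Var\ell_j(s)\le C(1+s)N.
\end{equation}
Indeed, given $x^*$, the rows are independent and each affects $\ell_j(s)$ by at most $\log(C_\eta/\eta)$. Also $\ell_j(s)$ is a $\sqrt{Ns}$-Lipschitz function of the standard gaussian vector $B_s/\sqrt s$. The Efron--Stein and gaussian Poincar\'e inequalities therefore bound the conditional variance. The conditional mean does not depend on $x^*$, because permutations within blocks preserve the model and act transitively on $\cX$.

\begin{lem}
\label{lem:initial}
Uniformly for $s$ in bounded sets,
\[
 \cF_0(s)\le\frac s2-h_0+\frac{h_0^3}{(h_0+s/4)^2}+o_N(1).
\]
\end{lem}

\begin{proof}
The quantity $N\cF_0(s)$ equals $Ns/2$ minus the mutual information between $x^*$ and $Y_s$. This mutual information is $\log|\cX|$ minus the conditional entropy of $x^*$ given $Y_s$. The $i$th coordinate of $Y_s$ is a gaussian observation of $x^*_i$ with signal-to-noise ratio $s/v_N$. By subadditivity, the conditional entropy is at most $\sum_i\mathfrak h(\bar m_i,s/v_N)$. By \eqref{eq:profile} and \eqref{eq:blocks}, this sum is $Nh(s/v)+o(N)$, locally uniformly in $s$. Now apply Proposition~\ref{ppn:spin-curve}.
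\end{proof}

\subsection{Adding one row}

\begin{lem}
\label{lem:one-row}
Fix $\delta,s_{\max}>0$. Uniformly over $0\le j<M$ and $0\le s\le s_{\max}$,
\[
 N\big(\cF_{j+1}(s)-\cF_j(s)\big)\le K_{j+1}\,\theta\big(\lambda_j(s+\delta)\big)+o_N(1).
\]
\end{lem}

\begin{proof}
We write $L=L_{j+1}$ and drop the subscript $j$ from $a,\Lambda,\lambda,\ell,\cG$ and $\la\cdot\ra$. Given $\cG_s$, the row $w^{j+1}$ has density $D_s(w)=\la L(w\cdot\sigma)\ra_s$ with respect to $\gamma$. Hence
\[
 N\big(\cF_{j+1}(s)-\cF_j(s)\big)=\E\int D_s\log D_s\,\de\gamma.
\]
For each $w$, $D_s(w)$ is a martingale in $s$, so the right side is nondecreasing in $s$. We may therefore replace $s$ by any larger time.

Let $\tau=N^{-1/4}$. Since $\lambda$ is nondecreasing with values in $[0,1]$, for large $N$ there is $r\in[s,s+\delta-\tau]$ with $\lambda(r+\tau)-\lambda(r)\le2\tau/\delta$. As $(a_t)$ is a martingale,
\begin{equation}
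\label{eq:flat}
 \E|a_t-a_r|^2=\lambda(t)-\lambda(r)\le2\tau/\delta\qquad\text{for }r\le t\le r+\tau.
\end{equation}
We show that the posterior overlap concentrates at time $r$.

First, \eqref{eq:ito-ll} shows that $\frac1\tau\int_r^{r+\tau}\Lambda_t\,\de t$ differs from $\frac2{N\tau}(\ell(r+\tau)-\ell(r))$ by at most $2/\sqrt{N\tau}$ in $L^2$. By \eqref{eq:var-ll}, the latter variable has standard deviation $O(1/(\tau\sqrt N))=o_N(1)$. Also $\E|\Lambda_t-\Lambda_r|\le2\sqrt{2\tau/\delta}$ by \eqref{eq:flat}. Therefore
\begin{equation}
\label{eq:Lambda-conc}
 \E|\Lambda_r-\lambda(r)|=o_N(1).
\end{equation}

Second, let $V_t=\Cov(\sigma^*\mid\cG_t)$. We use the covariance bound from stochastic localization \cite{Eld20}. Given $\cG_r$, the vector $(Y_{r+\tau}-Y_r)/(\tau\sqrt N)$ estimates $\sigma^*$ with error covariance $I_N/(N\tau)$. The posterior mean does at least as well, so $\E[V_{r+\tau}\mid\cG_r]\preceq I_N/(N\tau)$. By the law of total covariance,
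\[
 V_r=\E[V_{r+\tau}\mid\cG_r]+\E[(a_{r+\tau}-a_r)(a_{r+\tau}-a_r)^\top\mid\cG_r].
\]
Thus $\E\|V_r\|_\op\le1/(N\tau)+2\tau/\delta=o_N(1)$. Since $\tr V_r\le1$ and $|a_r|\le1$, independent posterior samples $\sigma^1,\sigma^2$ satisfy
\begin{equation}
\label{eq:thermal}
\begin{aligned}
 \la(\sigma^1\cdot\sigma^2-\Lambda_r)^2\ra_r&=\tr V_r^2+2a_r^\top V_ra_r\le3\|V_r\|_\op,\\
 \la(\sigma^1\cdot a_r-\Lambda_r)^2\ra_r&=a_r^\top V_ra_r\le\|V_r\|_\op.
\end{aligned}
\end{equation}

Now compare $D_r$ with $\bar D(w)=\E_{Z'}L(w\cdot a_r+\sqrt{1-\Lambda_r}\,Z')$. For $t\in[-1,1]$, let
\[
 \Gamma_L(t)=\E[L(Z)L(tZ+\sqrt{1-t^2}\,Z')].
\]
Expanding the square gives
\[
 \int(D_r-\bar D)^2\,\de\gamma=\la\Gamma_L(\sigma^1\cdot\sigma^2)\ra_r-2\la\Gamma_L(\sigma^1\cdot a_r)\ra_r+\Gamma_L(\Lambda_r).
\]
The map $u\mapsto L_u$ is continuous into $L^2(\gamma)$, so all the $L_a$ lie in a fixed compact subset of $L^2(\gamma)$. Each $\Gamma_L$ is continuous, and $L\mapsto\Gamma_L$ is continuous from $L^2(\gamma)$ to $C[-1,1]$. So the functions $\Gamma_{L_a}$ are equicontinuous. By \eqref{eq:thermal}, the last display has expectation $o_N(1)$.

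Both $D_r$ and $\bar D$ take values in $[\eta,C_\eta]$, where $x\log x$ is Lipschitz. Moreover $\int\bar D\log\bar D\,\de\gamma=I_L(\Lambda_r)$. By \eqref{eq:La} and \eqref{eq:Lambda-conc},
\[
 \E\int D_r\log D_r\,\de\gamma\le K_{j+1}\E\theta(\Lambda_r)+o_N(1)=K_{j+1}\theta(\lambda(r))+o_N(1).
\]
The lemma follows because $\lambda(r)\le\lambda(s+\delta)$. All error terms were uniform in $j$ and $s$.
\end{proof}

\subsection{Comparison with a supersolution}

For $z>0$ and $s\ge0$, define
\[
 \Theta(z,s)=\frac s2-z+\frac{z^3}{(z+s/4)^2},\qquad\zeta(z,s)=\frac z{z+s/4}\in(0,1].
\]
Then $\Theta(z,0)=0$, and differentiation gives
\begin{equation}
\label{eq:HJ}
 \partial_s\Theta=\frac{1-\zeta^3}2,\qquad-\partial_z\Theta=1-3\zeta^2+2\zeta^3=\theta(1-\zeta^3).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{ppn:entropy}]
Let $z_j=h_0-\frac1N\sum_{a\le j}K_a$. By \eqref{eq:G-split} and \eqref{eq:La}, for large $N$ all the $z_j$ lie in $[(h_0-K_0)/2,h_0]$. For $z$ in this interval, the second derivatives of $\Theta$ are bounded uniformly in $s\ge0$. Fix $\eps\in(0,1)$ and set
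\[
 \Delta_j(s)=\cF_j(s)-\Theta(z_j,s)-\eps s.
\]
By \eqref{eq:ito-ll}, $\cF_j(s)\le\cF_j(0)+s/2$, and so $\Delta_j(s)\le\Delta_j(0)+h_0-\eps s$. Thus $\Delta_j$ attains its maximum over $[0,\infty)$ at a point of $[0,h_0/\eps]$. Lemma~\ref{lem:initial} gives $\max\Delta_0\le o_N(1)$.

Let $s$ maximize $\Delta_{j+1}$, and write $\zeta=\zeta(z_{j+1},s)$. From $\Delta_{j+1}(s+\eps)\le\Delta_{j+1}(s)$, \eqref{eq:ito-ll} and \eqref{eq:HJ}, we get
\[
 \frac{\eps-\eps^2}2\,\lambda_{j+1}(s+\eps^2)\le\cF_{j+1}(s+\eps)-\cF_{j+1}(s)\le\frac\eps2(1-\zeta^3)+C\eps^2.
\]
Hence $\lambda_j(s+\eps^2)\le\lambda_{j+1}(s+\eps^2)\le1-\zeta^3+C\eps$, with $C$ independent of $\eps$. Apply Lemma~\ref{lem:one-row} with $\delta=\eps^2$. As $\theta$ is increasing and uniformly continuous,
\[
 \cF_{j+1}(s)-\cF_j(s)\le\frac{K_{j+1}}N\big(\theta(1-\zeta^3)+o_\eps(1)\big)+o(1/N),
\]
where $o_\eps(1)$ is independent of $j,N$ and vanishes as $\eps\to0$. On the other hand, \eqref{eq:HJ} gives
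\[
 \Theta(z_{j+1},s)-\Theta(z_j,s)=\frac{K_{j+1}}N\theta(1-\zeta^3)+O(1/N^2).
\]
Subtracting, we find
\[
 \max\Delta_{j+1}-\max\Delta_j\le\Delta_{j+1}(s)-\Delta_j(s)\le\frac{K_{j+1}}No_\eps(1)+o(1/N),
\]
uniformly in $j$. Summing over $j$ yields $0\le\cF_M(0)=\Delta_M(0)\le h_0\,o_\eps(1)+o_N(1)$. Let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Replica-symmetric upper bound}
\label{sec:upper}

In this section we prove Proposition~\ref{ppn:upper}. The disorder is gaussian, $q\in[0,1)$ is arbitrary, and constants may depend on $\alpha,\beta,q$.

\subsection{Interpolation}

Let $z\in\R^M$ and $z'\in\R^N$ be standard gaussian vectors, independent of each other and of $G$. For $t\in[0,1]$ and $r\ge0$, define
\begin{gather*}
 f_t(w)=\log\E\chi_\beta\big(w+\sqrt{(1-t)(1-q)}\,Z\big),\qquad w_a(x)=\sqrt t\,\frac{g^a\cdot x}{\sqrt N}+\sqrt{(1-t)q}\,z_a,\\
 \ell(t,r)=\frac1N\log\sum_{x\in\Sigma_N}\exp\Big(\sum_{a=1}^Mf_t(w_a(x))+r\,z'\cdot x\Big),\qquad\phi(t,r)=\E\ell(t,r).
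\end{gather*}
Then
\begin{equation}
\label{eq:endpoints}
 \phi(1,0)=p_{N,\beta},\qquad\phi(0,r)=\frac MN\sV_\beta(q)+\E\log2\ch(rZ).
\end{equation}
Let $\la\cdot\ra$ be the associated Gibbs average, with replicas $x^1,x^2,\ldots$. Write $\tau_a(x)=f_t'(w_a(x))$, which is uniformly bounded, and set
\[
 R_{ll'}=\frac{x^l\cdot x^{l'}}N,\qquad Q=\frac1N\sum_a\tau_a(x^1)\tau_a(x^2),\qquad\rho=\E\la R_{12}\ra.
\]
Note that $|Q|\le C$ and $\la Q\ra\ge0$. Gaussian integration by parts gives, for $0<t<1$,
\begin{equation}
\label{eq:interp}
 \partial_t\phi=-\tfrac12\E\la(R_{12}-q)Q\ra,\qquad\partial_r\phi=r(1-\rho).
\end{equation}
In the first formula, the one-replica terms cancel because $\partial_tf_t=-\frac{1-q}2(f_t''+(f_t')^2)$.

Fix $\eps\in(0,1)$ and let
\[
 \Phi(t)=\max_{r\ge0}\Big\{\phi(t,r)-\frac{(1-q)r^2}2+\eps r\Big\}.
\]
Since $\phi(t,r)\le\phi(t,0)+r$, the maximum is attained, and every maximizer has $r\le4/(1-q)$.

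\subsection{Positive correlation at a maximizer}

\begin{lem}
\label{lem:contact}
If $0<t<1$, $N\ge\eps^{-4}$, and $r$ attains the maximum defining $\Phi(t)$, then $\partial_t\phi(t,r)\le C\eps^{-1}N^{-1/4}$.
\end{lem}

\begin{proof}
The function being maximized has derivative $\eps>0$ at $r=0$. So $r>0$, and stationarity reads $r(\rho-q)=\eps$. In particular,
\begin{equation}
\label{eq:contact1}
 \rho>q,\qquad r\ge\eps.
\end{equation}
Maximality also gives
\begin{equation}
\label{eq:contact2}
 \phi(t,r+\delta)-\phi(t,r)-\delta\,\partial_r\phi(t,r)\le\delta^2/2\qquad\text{for }|\delta|\le\eps.
\end{equation}

Let $X_l=z'\cdot x^l/N$, so that $\partial_r\ell=\la X_1\ra$. By \eqref{eq:contact2}, $N\E\la(X_1-\la X_1\ra)^2\ra=\partial_r^2\phi\le1$. By the gaussian Poincar\'e inequality, $\Var\ell(t,r')\le C/N$ for $|r'-r|\le1$. As $\ell(t,\cdot)$ is convex, its derivative at $r$ lies between its two difference quotients with step $\delta$. Together with \eqref{eq:contact2}, this gives $\E|\la X_1\ra-\E\la X_1\ra|\le\delta+C/(\delta\sqrt N)$. Taking $\delta=N^{-1/4}$, we conclude that
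\[
 \E\big\la|X_1-\E\la X_1\ra|\big\ra\le CN^{-1/4}.
\]
Consequently $\E\la X_lQ\ra=r(1-\rho)\E\la Q\ra+O(N^{-1/4})$ for $l=1,3$. Integration by parts in $z'$ evaluates the left sides:
\[
 \E\la X_1Q\ra=r\E\la(1+R_{12}-2R_{13})Q\ra,\qquad\E\la X_3Q\ra=r\E\la(1+2R_{13}-3R_{34})Q\ra.
\]
Write $A_0=\E\la R_{12}Q\ra$, $A_1=\E\la R_{13}Q\ra$, $A_2=\E\la R_{34}Q\ra$ and $B=\rho\E\la Q\ra$. Dividing by $r\ge\eps$, we obtain two Ghirlanda--Guerra identities:
\[
 A_0-2A_1+B=O(\eps^{-1}N^{-1/4}),\qquad2A_1-3A_2+B=O(\eps^{-1}N^{-1/4}).
\]
They imply $A_0-B=3(A_0-2A_1+A_2)+O(\eps^{-1}N^{-1/4})$. But
\[
 A_0-2A_1+A_2=\frac1{N^2}\sum_{i,a}\E\big(\la x_i\tau_a\ra-\la x_i\ra\la\tau_a\ra\big)^2\ge0.
\]
Finally, \eqref{eq:interp} reads $\partial_t\phi=-\frac12(A_0-B)-\frac12(\rho-q)\E\la Q\ra$. The last term is nonpositive by \eqref{eq:contact1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ppn:upper}]
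By \eqref{eq:interp}, $\Phi$ is Lipschitz. At any $t\in(0,1)$ where it is differentiable, $\Phi'(t)=\partial_t\phi(t,r)$ for each maximizer $r$. So Lemma~\ref{lem:contact} and \eqref{eq:endpoints} give
\[
 p_{N,\beta}\le\Phi(1)\le\Phi(0)+C\eps^{-1}N^{-1/4}\le\frac MN\sV_\beta(q)+\sS(q)+\frac{4\eps}{1-q}+C\eps^{-1}N^{-1/4}.
\]
Let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{thebibliography}{BKMMZ19}

\bibitem[AC08]{AC08} D. Achlioptas and A. Coja-Oghlan. Algorithmic barriers from phase transitions. In \emph{FOCS}, 2008.

\bibitem[ALS21]{ALS21} E. Abbe, S. Li, and A. Sly. Proof of the contiguity conjecture and lognormal limit for the symmetric perceptron. In \emph{FOCS}, 2021.

\bibitem[APZ19]{APZ19} B. Aubin, W. Perkins, and L. Zdeborov\'a. Storage capacity in symmetric binary perceptrons. \emph{J. Phys. A}, 52, 2019.

\bibitem[AT24]{AT24} D. J. Altschuler and K. Tikhomirov. A note on the capacity of the binary perceptron. arXiv:2401.15092.

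\bibitem[BKMMZ19]{BKMMZ19} J. Barbier, F. Krzakala, N. Macris, L. Miolane, and L. Zdeborov\'a. Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci.}, 116, 2019.

\bibitem[BM11]{BM11} M. Bayati and A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inform. Theory}, 57, 2011.

\bibitem[BMN20]{BMN20} R. Berthier, A. Montanari, and P.-M. Nguyen. State evolution for approximate message passing with non-separable functions. \emph{Inf. Inference}, 9, 2020.

\bibitem[BNSX22]{BNSX22} E. Bolthausen, S. Nakajima, N. Sun, and C. Xu. Gardner formula for Ising perceptron models at small densities. In \emph{COLT}, 2022.

\bibitem[Bol14]{Bol14} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.}, 325, 2014.

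\bibitem[Bol19]{Bol19} E. Bolthausen. A Morita type proof of the replica-symmetric formula for SK. In \emph{Statistical Mechanics of Classical and Disordered Systems}. Springer, 2019.

\bibitem[CCM26]{CCM26} F. Camilli, P. Contucci, and E. Mingione. The replica-symmetric formula for the Shcherbina--Tirozzi model. arXiv:2612.04291.

\bibitem[CKPZ18]{CKPZ18} A. Coja-Oghlan, F. Krzakala, W. Perkins, and L. Zdeborov\'a. Information-theoretic thresholds from the cavity method. \emph{Adv. Math.}, 333, 2018.

\bibitem[CM26]{CM26} H.-B. Chen and J.-C. Mourrat. On Hamilton--Jacobi equations and perceptron models. arXiv:2611.20870.

\bibitem[Cov65]{Cov65} T. M. Cover. Geometrical and statistical properties of systems of linear inequalities with applications in pattern recognition. \emph{IEEE Trans. Electron. Comput.}, EC-14, 1965.

\bibitem[DS18]{DS18} J. Ding and N. Sun. Capacity lower bound for the Ising perceptron. arXiv:1809.07742.

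\bibitem[Eld20]{Eld20} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields}, 176, 2020.

\bibitem[GD88]{GD88} E. Gardner and B. Derrida. Optimal storage properties of neural network models. \emph{J. Phys. A}, 21, 1988.

\bibitem[GG98]{GG98} S. Ghirlanda and F. Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A}, 31, 1998.

\bibitem[GSV05]{GSV05} D. Guo, S. Shamai, and S. Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 51, 2005.

\bibitem[Hua24]{Hua24} B. Huang. Capacity threshold for the Ising perceptron. In \emph{FOCS}, 2024. arXiv:2404.18902.

\bibitem[JL26]{JL26} S. Jo and T. Lee. The exact online threshold for the asymmetric binary perceptron. arXiv:2609.02124.

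\bibitem[KM89]{KM89} W. Krauth and M. M\'ezard. Storage capacity of memory networks with binary couplings. \emph{J. Physique}, 50, 1989.

\bibitem[KR98]{KR98} J. H. Kim and J. R. Roche. Covering cubes by random half cubes, with applications to binary neural networks. \emph{J. Comput. System Sci.}, 56, 1998.

\bibitem[Mou21a]{Mou21a} J.-C. Mourrat. Hamilton--Jacobi equations for mean-field disordered systems. \emph{Ann. H. Lebesgue}, 4, 2021.

\bibitem[Mou21b]{Mou21b} J.-C. Mourrat. Nonconvex interactions in mean-field spin glass models. \emph{Probab. Math. Phys.}, 2, 2021.

\bibitem[Nak25]{Nak25} S. Nakajima. Uniqueness of replica-symmetric saddle point for Ising perceptron. arXiv:2512.23195.

\bibitem[NS23]{NS23} S. Nakajima and N. Sun. Sharp threshold sequence and universality for Ising perceptron models. In \emph{SODA}, 2023.

\bibitem[OAI26]{OAI26} OpenAI. The free energy of the Ising random perceptron. Preprint, September 2026. \texttt{github.com/openai/math}.

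\bibitem[PX21]{PX21} W. Perkins and C. Xu. Frozen 1-RSB structure of the symmetric Ising perceptron. In \emph{STOC}, 2021.

\bibitem[Shm26]{Shm26} Y. Shmalo. The storage capacity of the Ising perceptron: verification of the outstanding numerical conditions. arXiv:2607.11010.

\bibitem[ST03]{ST03} M. Shcherbina and B. Tirozzi. Rigorous solution of the Gardner problem. \emph{Comm. Math. Phys.}, 234, 2003.

\bibitem[Tal95]{Tal95} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES}, 81, 1995.

\bibitem[Tal99]{Tal99} M. Talagrand. Intersecting random half cubes. \emph{Random Structures Algorithms}, 15, 1999.

\bibitem[Tal11]{Tal11} M. Talagrand. \emph{Mean Field Models for Spin Glasses, Volume II}. Springer, 2011.

\bibitem[Tal21]{Tal21} M. Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes}, second edition. Springer, 2021.

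\bibitem[Wen62]{Wen62} J. G. Wendel. A problem in geometric probability. \emph{Math. Scand.}, 11, 1962.

\bibitem[Xu21]{Xu21} C. Xu. Sharp threshold for the Ising perceptron model. \emph{Ann. Probab.}, 49, 2021.

\end{thebibliography}

\appendix

\section{Hard constraints and general disorder}
\label{app:hard}

This appendix proves Proposition~\ref{ppn:hard}. The entries of the disorder have an arbitrary fixed law with mean $0$ and variance $1$.

\subsection{Adding one hard constraint}

We use two theorems of Talagrand. Let $\epsilon\in\{\pm1\}^N$ be uniform, let $\tau^1,\ldots,\tau^n\in\R^N$, and put $S=\max_l\epsilon\cdot\tau^l$. The constants below are universal.
\begin{itemize}
\item (Sudakov minoration \cite[Chapter 6]{Tal21}.) If $|\tau^l-\tau^{l'}|\ge a$ for $l\ne l'$, and $\|\tau^l\|_\infty\le b$ for all $l$, then $\E S\ge c\min(a\sqrt{\log n},a^2/b)$.
\item (Convex concentration \cite{Tal95}.) If $|\tau^l|\le b'$ for all $l$, then $\PP(|S-\E S|\ge t)\le Ce^{-c(t/b')^2}$.
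\end{itemize}

Versions of the next lemma for subgaussian disorder, with stronger tail bounds, appear in \cite{Tal11,Xu21,NS23}.

\begin{lem}
\label{lem:add-one}
Fix $\delta>0$. For a probability measure $\mu$ on $\Sigma_N$ whose atoms are all at most $e^{-\delta N}$, and a random pattern $g\in\R^N$, let
\[
 X=\mu\{x:g\cdot x\ge\kappa\sqrt N\},\qquad T=\min(\log(1/X),N).
\]
The family of all such variables $T$, as $N$ and $\mu$ vary, is uniformly integrable.
\end{lem}

\begin{proof}
We first extract a component of independent signs from $g$. Let $g'$ be an independent copy of $g$, and choose $d\in(0,1)$ such that
\[
 p=\PP\big(d\le|g_1-g_1'|/2\le1/d\big)>0.
\]
If $|g_i-g_i'|/2\in[d,1/d]$, put $t_i=|g_i-g_i'|/2$ and $y_i=(g_i+g_i')/2$. Otherwise put $t_i=0$ and $y_i=g_i$. By exchangeability of $(g_i,g_i')$, we can write $g_i=y_i+\epsilon_it_i$, where $\epsilon$ is a uniform sign vector independent of $(y,t)$. The pairs $(y_i,t_i)$ are i.i.d., with $\E y_i=0$ and $\E y_i^2\le1$. Define
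\[
 B=\int\frac{(y\cdot x)^2}N\,\mu(\de x),\qquad A=\{x:(y\cdot x)^2\le2BN\}.
\]
Then $\mu(A)\ge\frac12$ by Markov's inequality.

Call $x,x'$ \emph{separated} if they differ in at least $p\rho N/2$ coordinates with $t_i>0$. Here $\rho\in(0,\frac12)$ is chosen so that Hamming balls of radius $\rho N$ contain at most $e^{\delta N/2}$ points. Two independent samples from $\mu$ are within distance $\rho N$ with probability at most $e^{-\delta N/2}$. By the Chernoff bound over $t$, they therefore fail to be separated with probability at most $2e^{-c_0N}$, for some $c_0\in(0,1)$.

Let $2\le n\le e^{c_0N/3}$. Given $(y,t)$, sample $x^1,\ldots,x^n$ independently from $\mu(\cdot\mid A)$, independently of $\epsilon$. Since $\mu(\cdot\mid A)\le2\mu$, all pairs are separated except with probability $4n^2e^{-c_0N}\le4/n$. When they are, the vectors $\tau^l=(t_ix^l_i/\sqrt N)_{i\le N}$ satisfy
\[
 |\tau^l-\tau^{l'}|\ge d\sqrt{2p\rho},\qquad\|\tau^l\|_\infty\le\frac1{d\sqrt N},\qquad|\tau^l|\le\frac1d.
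\]
As $\log n\le N$, the two theorems above give $\max_l\epsilon\cdot\tau^l\ge c_1\sqrt{\log n}$, except with conditional probability $Cn^{-c}$. If also $\kappa+\sqrt{2B}\le c_1\sqrt{\log n}$, then some $x^l$ satisfies $g\cdot x^l\ge\kappa\sqrt N$.

On the other hand, given $(y,t,\epsilon)$ with $X\le1/(4n)$, each sample satisfies the constraint with probability at most $1/(2n)$. So with probability at least $\frac12$, none does. It follows that
\[
 \PP\Big(X\le\frac1{4n}\Big)\le\PP\big(\kappa+\sqrt{2B}>c_1\sqrt{\log n}\big)+Cn^{-c}.
\]
For $w\le N$ larger than a suitable constant $w_0$, take $n=\lfloor e^{c_0w/3}\rfloor$. This gives
\[
 \PP(T>w)\le\PP(B>cw)+Ce^{-cw}\qquad(w\ge w_0).
\]
The same bound is trivial for $w>N$.

It remains to see that the variables $B$ are uniformly integrable. Split each $y_i$ into the centered versions of $y_i\one\{|y_i|\le R\}$ and $y_i\one\{|y_i|>R\}$. This writes $y\cdot x/\sqrt N$ as the sum of a term with fourth moment at most $CR^4$ and a term with second moment at most $\E[y_1^2\one\{|y_1|>R\}]$. So the variables $(y\cdot x)^2/N$ are uniformly integrable over all $N$ and $x$, and hence so are their averages $B$.
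\end{proof}

\subsection{Proof of Proposition~\ref{ppn:hard}}

For (a), view $\log Z_{N,\beta}$ as a function of one entry of $G$. Its second and third derivatives are bounded by $C/N$ and $C/N^{3/2}$, since $\log\chi_\beta$ has bounded derivatives. Expand to second order at $0$. Replacing this entry by a standard gaussian changes $\E\log Z_{N,\beta}$ by at most
\[
 \frac CN\,\E\min\Big((g^1_1)^2,\frac{|g^1_1|^3}{\sqrt N}\Big)+\frac C{N^{3/2}}=o(1/N),
\]
by dominated convergence. There are $MN$ entries, so $\frac1N\E\log Z_{N,\beta}-p_{N,\beta}\to0$. Now apply \eqref{eq:mcdiarmid}.

For (b), let $Z^{(j)}$ be the partition function in which the first $j$ constraints are hard and the others have weight $\chi_\beta$. Thus $Z^{(0)}=Z_{N,\beta}$ and $Z^{(M)}=Z_N$. Let $Z^-$ be obtained from $Z^{(j)}$ by deleting the $j$th constraint, and condition on all rows except $g^j$.

If $Z^-\le e^{\delta N}$, then $\log_\delta Z^{(j-1)}=\log_\delta Z^{(j)}=\delta N$. Otherwise the Gibbs measure $\mu$ of $Z^-$ has atoms at most $e^{-\delta N}$, because all weights are at most $1$. With $X,T$ as in Lemma~\ref{lem:add-one} for $g=g^j$, we have
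\[
 Z^{(j)}=XZ^-,\qquad Z^{(j-1)}=(X+Y)Z^-,\qquad Y=\int(\chi_\beta-\one_{[\kappa,\infty)})\Big(\frac{g^j\cdot x}{\sqrt N}\Big)\,\mu(\de x).
\]
Since $X+Y\le1$ and $Z^-\le2^N$, the difference $\log_\delta Z^{(j-1)}-\log_\delta Z^{(j)}$ is at most $T$. It is also at most $Y/X$ when $X>0$. So for any $0<w<N$,
\[
 0\le\log_\delta Z^{(j-1)}-\log_\delta Z^{(j)}\le e^wY+T\one\{T>w\}.
\]
By Lindeberg's central limit theorem, applied along arbitrary sequences $x\in\Sigma_N$, we have $\E Y\le\E(\chi_\beta-\one_{[\kappa,\infty)})(Z)+o_N(1)$ uniformly in $\mu$. The main term tends to $0$ as $\beta\to\infty$. By Lemma~\ref{lem:add-one}, $\E[T\one\{T>w\}]\to0$ as $w\to\infty$, uniformly in $N$ and $\mu$. Summing over $j$, and letting $N$, then $\beta$, then $w$ tend to infinity, proves (b).

For (c), condition on $S_N^j$. If $|S_N^j|\le e^{\delta N}$, both truncated logarithms equal $\delta N$. Otherwise, apply Lemma~\ref{lem:add-one} to the uniform measure on $S_N^j$. The difference of the truncated logarithms is at most $T$, whose expectation is bounded uniformly. \qed

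\end{document}
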